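\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{re}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ji}{J^{\rm in}}
\newcommand{\Jo}{J^{\rm out}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{On the stable implosion of three-dimensional compressible isentropic flows with density-dependent bulk viscosity and external potential forces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Vaigant and Kazhikhov proved that the two-dimensional compressible Navier--Stokes equations with constant shear viscosity and bulk viscosity $\rho^\beta$, $\beta>3$, have global classical solutions for arbitrarily large data. We prove that the corresponding statement in three dimensions is false. For every sufficiently large $\beta$, every adiabatic exponent $\gamma\in(1,\beta]$ and every smooth, rapidly decreasing radial potential with a non-vacuum steady state, there is an open set of spherically symmetric data for which the density and the velocity become unbounded in finite time. These data have strictly positive density and arbitrarily small energy. The singularity is formed by a compression front converging to the origin, and its rates approach those of Rayleigh's collapsing cavity as $\beta\to\infty$. The proof uses maximum principles and integral identities, and requires no self-similar profile or spectral analysis.

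\section{Introduction}

We consider a viscous isentropic gas which fills $\R^3$ and is subject to a potential force. Its density $\rho$ and velocity $\bu$ satisfy
\begin{align}
\rho_t+\dv(\rho\bu)&=0,\label{1.1}\\
(\rho\bu)_t+\dv(\rho\bu\otimes\bu)+\nabla P(\rho)
&=\mu\Delta\bu+\nabla\big((\mu+\lambda)\dv\bu\big)+\rho\nabla f.\label{1.2}
\end{align}
Here $P(\rho)=A\rho^\gamma$ with $A>0$ and $\gamma>1$, and $f=f(x)$ is given. The viscosities obey the Vaigant--Kazhikhov law
\begin{equation}\label{1.3}
\mu={\rm const}>0,\qquad \lambda=\rho^\beta .
\end{equation}
For a constant $\rho_\infty>0$ we impose
\begin{equation}\label{1.4}
(\rho,\bu)(x,0)=(\rho_0,\bu_0)(x),\qquad
(\rho,\bu)\to(\rho_\infty,0)\quad\text{as }|x|\to\infty .
\end{equation}

When both viscosities are constant, global regularity is known under smallness assumptions. Matsumura and Nishida \cite{MN} treated small perturbations in $H^3$. Building on estimates of Hoff \cite{Hoff}, Huang, Li and Xin \cite{HLX} allowed large oscillations and vacuum when the energy is small, and Li, Zhang and Zhao \cite{LZZ} extended this to arbitrarily large potential forces. In \cite{LZZ} the admissible energy depends on bounds for $\sup\rho_0$ and $\|\nabla\bu_0\|_{L^2}$. For large data one has the weak solutions of Lions \cite{Lions} and of Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}.

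The law \eqref{1.3} is of special interest because in two dimensions it removes the need for smallness. Vaigant and Kazhikhov \cite{VK} obtained global classical solutions with large periodic data for every $\beta>3$. Their result has been extended to $\beta>4/3$, to vacuum, to the whole plane and to bounded domains; see \cite{HL,JWX,FLL}. It is natural to ask whether a sufficiently large $\beta$ has the same effect in three dimensions. To our knowledge this has remained open even in spherical symmetry, where the difficulty is to control the density at the center; see \cite{GWW}.

In the opposite direction, Vaigant \cite{Va} produced unbounded density by means of an unbounded force, and Xin \cite{Xin} proved non-existence results for compactly supported density. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed smooth imploding solutions for constant viscosities and almost every $\gamma<1+2/\sqrt3$. Particular values of $\gamma$, positive far-field density and non-radial data were treated in \cite{BCG,CGSS,SWWZ}. The method has been extended to viscosities proportional to a small power of the density \cite{CLZ} and to heat-conducting flows \cite{GH}. These constructions start from a self-similar Euler flow and treat viscosity as a perturbation, and they give blow-up on a set of data of finite codimension. For degenerate viscosities of Bresch--Desjardins type, radial global regularity results are proved in \cite{CZZ,HB2}, and a sign criterion for blow-up in a ball is given in \cite{HB1}. None of these works covers \eqref{1.3}.

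The purpose of this paper is to answer the question above in the negative, and to show that the failure of regularity is stable under spherically symmetric perturbations.

We first fix some notation. We assume that $f$ is a radial Schwartz function with
\begin{equation}\label{1.5}
\inf f>-\frac{A\gamma}{\gamma-1}\rho_\infty^{\gamma-1}.
\end{equation}
Its size is otherwise arbitrary, and $f=0$ is allowed. As in \cite{LZZ}, the steady state $(\rho_s,0)$ is given by
\[
\rho_s=\Big(\rho_\infty^{\gamma-1}+\frac{\gamma-1}{A\gamma}f\Big)^{1/(\gamma-1)},\qquad \inf\rho_s>0,
\]
and the initial energy is
\[
C_0=\int_{\R^3}\Big(\frac12\rho_0|\bu_0|^2+G(\rho_0)\Big)dx,\qquad
G(\rho)=\rho\int_{\rho_s}^\rho\frac{P(\xi)-P(\rho_s)}{\xi^2}\,d\xi\ge0 .
\]
Let $X$ be the set of data of the form $\rho_0=\rho_0(|x|)$, $\bu_0=u_0(|x|)x/|x|$ with $(\rho_0-\rho_\infty,\bu_0)\in H^5(\R^3)$ and $\inf\rho_0>0$. We give it the $H^5$ topology. Each datum in $X$ generates a unique classical solution on a maximal interval $[0,T^*)$; see Lemma \ref{lem2.1}.

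\begin{thm}\label{thm1.1}
For every $\ve\in(0,1/10)$ there is $\beta_0$, depending only on $\ve$, with the following property. Let
\[
\beta\ge\beta_0,\qquad 1<\gamma\le\beta,\qquad \mu,A,\rho_\infty>0,
\]
and let $f$ be as above. Then for every $\ve_0>0$ there is a non-empty open set $\mathcal O\subset X$ such that:

{\rm(i)} Every datum in $\mathcal O$ has $C_0<\ve_0$, and $\mathcal O$ contains $C^\infty$ data equal to $(\rho_s,0)$ for $|x|\ge\ve_0$.

{\rm(ii)} For every datum in $\mathcal O$, the solution of \eqref{1.1}--\eqref{1.4} has $T^*<\ve_0$. There is a constant $C$ such that, for $0\le t<T^*$,
\begin{gather}
C^{-1}(T^*-t)^{-\frac15+\ve}\le\|\rho(t)\|_{L^\infty}^\beta\le C(T^*-t)^{-\frac15-\ve},\label{1.6}\\
\|\bu(t)\|_{L^\infty}\ge C^{-1}(T^*-t)^{-\frac35+\ve}.\label{1.7}
\end{gather}

{\rm(iii)} For $0\le t<T^*$ the same solution satisfies
\begin{gather}
C^{-1}\le\rho(x,t)^\beta\le C\big(1+|x|^{-\frac12-\ve}\big)\quad\text{for all }x,\label{1.8}\\
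\rho(x,t)\le C\quad\text{for }|x|\le C^{-1}(T^*-t)^{\frac25+\ve}.\label{1.9}
\end{gather}
\end{thm}

\begin{re}
For each fixed $\gamma>1$, global regularity therefore fails in three dimensions for all large $\beta$, although it holds for these $\beta$ in two dimensions. In our construction $\sup\rho_0$ stays bounded as $\ve_0\to0$. Thus, for the law \eqref{1.3}, a small-energy theorem like that of \cite{LZZ} cannot hold with a threshold that depends on the data only through $\sup\rho_0$.
\end{re}

\begin{re}
The singularity differs from the one in \cite{MRRS}. By \eqref{1.9} the density at the center stays bounded, and by \eqref{1.8} the large values of the density occur in a shell shrinking to the center. No unstable modes have to be removed: $\mathcal O$ is defined by the strict inequalities \eqref{D1}--\eqref{D4} below. The exponent $2/5$ is the one found by Rayleigh \cite{Ra} for an empty cavity in an incompressible liquid.
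\end{re}

\begin{re}
The value of $\beta_0$ given by the proof is very large. We make no claim for moderate $\beta$, for constant $\lambda$, or about perturbations without symmetry.
\end{re}

Let us explain the proof, starting with a formal computation. Write $\bu=u(r,t)x/r$ and $H=-\int_0^\infty\rho u\,dr$. As long as the gas at the center is undisturbed, the momentum equation gives, up to small errors,
\begin{equation}\label{1.10}
H'=2\int_0^\infty\frac{\rho u^2}{r}\,dr,\qquad \rho^\beta\lesssim\beta H .
\end{equation}
If $\beta$ is large, compressed gas has density close to $d=H^{1/\beta}$, and this number hardly changes when $H$ is multiplied by a large factor. The compressed gas thus behaves as a liquid, and the much lighter gas inside it as a cavity of radius $R(t)$. With $u=-q(t)/r^2$ in the liquid, we have $H=dq/R$ and $R'=-q/R^2$, so \eqref{1.10} gives $H\sim R^{-1/2}$. Consequently $R|R'|=H/d\to\infty$. The front outruns viscous diffusion in the light gas, which is consistent with the center being undisturbed.

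We make this rigorous by induction over the radii $R_j=\Gamma^{-j}R_0$. The basic tool is an upper bound for $\dv\bu$, which makes the inward volume flux essentially monotone in $r$. It follows from a maximum principle for the effective viscous flux, an idea used in one dimension by Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP}. We also use radial forms of the density representation of \cite{KS,VK} and of the effective velocity of \cite{Ka,BD}.

Three facts have to be established at every scale. First, the gas ahead of the front hardly moves, and each particle is strongly compressed when the front reaches it (Lemma \ref{lem3.1}). Second, the fluid left at larger scales contributes little to $H$ (Lemma \ref{lem3.3}). Third, the thin layer behind the front reaches the density $d$ before it occupies a significant volume at the next scale. This last fact follows from the acceleration of the front, because a layer can accelerate only if it receives an impulse from outside, and that impulse compresses it (Lemma \ref{lem4.3}).

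Section 2 contains the identities, the maximum principles and a continuation criterion. In Section 3 we state the inductive step and estimate the flow on the two sides of the front. Section 4 completes the inductive step, and Theorem \ref{thm1.1} is proved in Section 5.

\section{Auxiliary lemmas}

If $a=\rho_s(0)$, then $(a^{-1}\rho,a^{1-\beta}\bu)(x,a^{1-\beta}t)$ solves a system of the same form, with the same $\beta,\gamma$ and different $\mu,A,\rho_\infty,f$. We may therefore assume throughout that
\[
\rho_s(0)=1,\qquad 1<\gamma\le\beta .
\]

The following local theory is classical; see \cite{Nash,VH}. Its last assertion follows from the usual $H^5$ energy estimate with Moser's product and commutator inequalities.

\begin{lem}\label{lem2.1}
For each datum in $X$, problem \eqref{1.1}--\eqref{1.4} has a unique maximal solution with
\[
(\rho-\rho_\infty,\bu)\in C([0,T^*);H^5)\cap C^1([0,T^*);H^3),\qquad \bu\in L^2_{\rm loc}([0,T^*);H^6),
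\]
and $\inf\rho>0$ on compact time intervals. It is spherically symmetric. If $T^*<\infty$, then $\|(\rho,\rho^{-1},\bu,\nabla\rho,\nabla\bu)(t)\|_{L^\infty}$ is unbounded on $[0,T^*)$.
\end{lem}

For such a solution we write $\bu=u\,x/r$ and set
\[
D=\dv\bu,\qquad \nu=2\mu+\rho^\beta,\qquad
\theta=\int_1^\rho\frac{\nu(s)}s\,ds,\qquad \Pi=P-\nu D .
\]
Thus $-\Pi$ is the effective viscous flux, and
\begin{equation}\label{2.1}
\rho^\beta\le1+\beta\theta_+ .
\end{equation}
Since $\Delta\bu=\nabla D$, equation \eqref{1.2} reads $\rho\dot\bu+\nabla\Pi=\rho\nabla f$, where the dot denotes the material derivative.

We label particles by the mass coordinate $m=\int_0^r\rho s^2ds$ and regard all quantities as functions of $(m,t)$. The dot is then the time derivative at fixed $m$, and $\partial_r=\rho r^2\partial_m$. With $z=r^3/3$,
\begin{equation}\label{2.2}
z_m=\frac1\rho,\qquad \dot z=r^2u,\qquad \dot u=-r^2\Pi_m+f_r,\qquad \dot\theta=\Pi-P .
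\end{equation}
We also define
\begin{gather*}
w=-\frac ur,\qquad h=\frac1r\Big(u+\frac{\theta_r}\rho\Big),\qquad \kappa=\frac{\gamma P}{\nu},\\
I(m,t)=-\int_m^\infty\frac u{r^2}\,dm',\qquad
K(m,t)=\int_m^\infty\frac{u^2}{r^3}\,dm',\qquad \Psi=\theta+I .
\end{gather*}
All of these are continuous up to $m=0$.

\begin{lem}\label{lem2.2}
With $E_0=C_0/(4\pi)$, one has
\begin{equation}\label{2.3}
\frac12\int_0^\infty u^2dm+2\mu\int_0^t\!\int_0^\infty D^2r^2\,dr\,ds\le E_0 .
\end{equation}
Moreover, $\Psi_m=h/r$, and
\begin{align}
\dot\Psi&=2K-P+P(\rho_\infty)-\int_r^\infty\rho f_r\,dr',\label{2.4}\\
\dot h&=-wh-2w^2-\kappa(h+w)+f_r/r .\label{2.5}
\end{align}
\end{lem}

\begin{proof}
Inequality \eqref{2.3} is the energy estimate, obtained by multiplying \eqref{1.2} by $\bu$. By \eqref{2.2}, the material derivative of $u/r^2$ is $-\Pi_m-2u^2/r^3+f_r/r^2$. Integrating over $(m,\infty)$ and using $\dot\theta=\Pi-P$ gives \eqref{2.4}. Next, $\Psi_m=\theta_m+u/r^2=h/r$. Differentiating \eqref{2.4} in $m$ and using $P_m=\kappa\theta_m=\kappa(h+w)/r$ gives \eqref{2.5}.
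\end{proof}

Since $\rho\nu'/\nu\to\beta\ge\gamma$ as $\rho\to\infty$, we can fix $P_0\ge2$ such that
\begin{equation}\label{2.6}
\Big(\frac13+\frac{\rho\nu'}\nu\Big)(P+P_0)>\gamma P\quad\text{for all }\rho>0 .
\end{equation}
Put $P_1=P_0+1$ and
\[
\Xi(\rho)=\int_1^\rho\frac{\nu(s)}{s^2}\,ds,\qquad
b_0=1+\sup_{r>0}\frac{|\partial_r\Xi(\rho_s)|}{r}.
\]
Fix a constant $b$ larger than each of
\[
2,\quad b_0,\quad \sup_{\rho>0}\frac{P+P_1}{\nu},\quad \|\Delta f\|_{L^\infty},\quad
\|f_r/r\|_{L^\infty},\quad \int_0^\infty|f_r|\,dr .
\]
The third quantity is finite because $\gamma\le\beta$.

\begin{lem}\label{lem2.3}
Assume that $\nu D\le1$ and $h\le b_0$ at $t=0$. Let $T<T^*$ satisfy $T\le1/(2b)$ and $\int_0^T\|\nu\|_{L^\infty}dt\le1/b$. Then on $[0,T]$,
\begin{equation}\label{2.7}
\Pi\ge-P_1,\qquad D\le b,\qquad w\ge-b/3,\qquad h\le2b .
\end{equation}
At any spatial local maximum of $w$ where $w\ge2\gamma b$, including one at $r=0$,
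\begin{equation}\label{2.8}
\dot w\le9\beta w^2 .
\end{equation}
\end{lem}

\begin{proof}
Since $\nabla\bu$ is symmetric, $\dot D=\dv\dot\bu-|\nabla\bu|^2$. Hence
\[
\dot\Pi=\nu\dv(\rho^{-1}\nabla\Pi)+\nu|\nabla\bu|^2+\rho\nu'D^2-\gamma PD-\nu\Delta f .
\]
The function $\Pi+b\int_0^t\|\nu\|_{L^\infty}ds$ exceeds $-P_0$ initially and near spatial infinity. At a first point where it equals $-P_0$, we would have $\nu D\ge P+P_0$. Since $|\nabla\bu|^2\ge D^2/3$, its material derivative there would be at least
\[
D\Big[\Big(\frac13+\frac{\rho\nu'}\nu\Big)(P+P_0)-\gamma P\Big]>0,
\]
which is impossible. Thus $\Pi\ge-P_1$. It follows that $D\le(P+P_1)/\nu\le b$, and integration gives $w\ge-b/3$. Where $h\ge b$, \eqref{2.5} gives $\dot h\le bh/3+b\le bh$. So $h\le be^{bT}\le2b$.

Finally, $D=-3w-rw_r$ and $\rho_r/(\rho r)=\rho(h+w)/\nu$. Therefore
\[
\dot w=w^2+\frac\nu\rho\Big(w_{rr}+\frac4rw_r\Big)
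+(h+w)\Big(\kappa+\frac{\rho\nu'}\nu(3w+rw_r)\Big)-\frac{f_r}r .
\]
At a maximum as in the statement, the right side is at most
$w^2+(2b+w)(\gamma b+3\beta w)+b\le9\beta w^2$.
\end{proof}

The last lemma of this section shows that the solution cannot break down before the front reaches the origin.

\begin{lem}\label{lem2.4}
If $T^*<\infty$ and $\rho,\rho^{-1}$ are bounded on $\R^3\times[0,T^*)$, then
$\int_0^{T^*}\|w\|_{L^\infty}dt=\infty$.
\end{lem}

\begin{proof}
Suppose that the integral is finite. By \eqref{2.5}, $v=rh=u+\theta_r/\rho$ satisfies
\[
\dot v=-2wv+2wu-\kappa(v-u)+f_r .
\]
Also $|\rho_r|\le C|v-u|$, and
\[
\rho\dot u=\nu\Big(u_{rr}+\frac2ru_r-\frac{2u}{r^2}\Big)+\nu_rD-P_r+\rho f_r .
\]
At a positive maximum or a negative minimum of $u$, the first term on the right has the favorable sign and $D=-2w$. Thus $Y=\|u\|_{L^\infty}+\|v\|_{L^\infty}$ obeys $Y'\le C(1+\|w\|_{L^\infty})(1+Y)$. By Gronwall's inequality, $\bu$ and $\nabla\rho$ are bounded.

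It follows that $|\bu_t-(\nu/\rho)\Delta\bu|\le C(1+|\nabla\bu|)$. The coefficient $\nu/\rho$ is bounded, uniformly positive and uniformly Lipschitz in $x$. The interior $W^{2,1}_p$ estimate with $p>5$, which needs no continuity of this coefficient in $t$ (see \cite{Kr}), bounds $\nabla\bu$ on $\R^3\times[T^*/2,T^*)$. This contradicts Lemma \ref{lem2.1}.
\end{proof}

\section{A priori estimates on the two sides of the front}

In Sections 3 and 4, the constants $c,C$ and those implicit in $O(\cdot)$ are absolute. The parameters are chosen in the following order.

\begin{enumerate}
\item Fix a large number $\Gamma$, and put $\delta=\Gamma^{-10}$ and $\eta=\Gamma^{-1/2}$.
\item Choose $\beta_0\ge\Gamma$ so that
\begin{equation}\label{3.1}
(\beta\Gamma^{20})^{1/\beta}\le1+\delta\quad\text{for all }\beta\ge\beta_0 .
\end{equation}
Then fix $\beta\ge\beta_0$ and $\gamma,\mu,A,\rho_\infty,f$. This determines $b$.
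\item Choose $\rho_\flat\ge2\Gamma^{16}$ so that $\theta\le\rho^\beta/2$ and $\nu\le2\rho^\beta$ whenever $\rho\ge\rho_\flat/2$. Put
\[
\Theta=\max\big\{\theta(4),-\theta(\tfrac14\inf\rho_s)\big\},\qquad \Lambda=\theta(\rho_\flat)+\Theta+10 .
\]
We write $C_\sharp$ for constants depending on the quantities fixed so far.
\item Take $H_0$ sufficiently large, and then $R_0>0$ sufficiently small.
\end{enumerate}
None of these choices depends on the step of the induction. Set
\[
R_j=\Gamma^{-j}R_0,\quad m_j=R_j^3\quad(j\ge-2),\qquad
d_0=H_0^{1/\beta},\quad M_0=d_0m_0,\quad M_{-1}=d_0m_{-1},
\]
and
\[
\Ji(m,t)=\int_0^m\frac{|u|}{r^2}\,dm',\qquad \Jo(m,t)=\int_m^\infty\frac{|u|}{r^2}\,dm' .
\]
Let $\mathcal O(H_0,R_0)$ be the set of data in $X$ which satisfy, at $t=0$,
\begin{gather}
\inf\frac{\rho}{\rho_s}>\frac12,\qquad \sup\nu D<1,\qquad \sup h<b_0,\label{D1}\\
|I(0,0)-H_0|<1,\qquad \sup\theta+\Jo(0,0)<\frac32H_0,\qquad E_0<\frac{4H_0^2R_0}{d_0},\label{D2}\\
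\left\{
\begin{array}{ll}
\rho<2,\quad |w|<1&\text{for }0\le m\le m_0/2,\\[1mm]
\rho>\frac12,\quad \Psi(m,0)>\Psi(0,0)-1&\text{for }0\le m\le m_0,
\end{array}\right.\label{D3}\\
\rho>(1-\delta)d_0\min\{1,m/M_0\}^{1/\beta}\quad\text{for }m_0\le m\le M_{-1}.\label{D4}
\end{gather}
These conditions describe a dense shell moving inward around a nearly motionless core. Since $H^5$ embeds in $C^3_b$, the quantities involved depend continuously on the data, uniformly on the indicated ranges. Hence $\mathcal O(H_0,R_0)$ is open in $X$.

Consider a solution with data in this set. We define the time at which the front reaches the particle $m$ by
\[
\tau(m)=\inf\{t\in[0,T^*):\Ji(m,t)\ge\Lambda\},\qquad \inf\emptyset=\infty .
\]
It is nonincreasing in $m$, and $\tau(m_1)>0$ by \eqref{D3}. Put $t_0=0$ and $t_j=\tau(m_j)$ for $j\ge1$. We introduce the functionals
\[
H(t)=H_0+2\int_0^tK(0,s)\,ds,\qquad
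\Phi(T)=\sup_{0\le t\le T}\int_0^{M_{-1}}\frac{dm}r+\int_0^T\|\nu\|_{L^\infty}dt .
\]
When $t_j<\infty$, we set
\[
H_j=H(t_j),\quad d_j=H_j^{1/\beta},\quad e_j=\frac{d_j}{H_j},\quad M_j=d_jm_j,\quad
M_j^*=M_{\max\{j-2,-1\}} .
\]
Thus $m_j$ and $M_j$ measure the mass of light and of compressed gas at the scale $R_j$, and $1/e_j$ measures the Reynolds number of the front in the light gas.

The inductive step is the following statement.

\begin{pro}\label{pro3.1}
Let $k\ge0$, $t_k\le T\le t_{k+1}$ and $T<T^*$. Suppose that
\begin{gather}
\frac12\Gamma^{1/2}\le\frac{H_{j+1}}{H_j}\le2\Gamma^{1/2},\qquad
t_{j+1}-t_j\le\Gamma^2e_jR_j^2\qquad(0\le j<k),\label{B1}\\
\rho(m,t_j)\ge(1-\delta)d_j(m/M_j)^{1/\beta}\quad\text{for }m_{j-2}\le m\le M_j\qquad(0\le j\le k),\label{B2}\\
H(T)\le\Gamma H_k,\qquad T-t_k\le\Gamma^2e_kR_k^2,\qquad \Phi(T)\le b^{-2}.\label{B3}
\end{gather}
Then \eqref{B3} holds with each right side divided by $2$. If $T=t_{k+1}$, then \eqref{B1} and \eqref{B2} hold with $k+1$ in place of $k$.
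\end{pro}

\begin{proof}
Combine Lemmas \ref{lem4.2} and \ref{lem4.3} below.
\end{proof}

Until the end of Section 4 we assume the hypotheses of this proposition and work on $[0,T]$. We first record some immediate consequences. By \eqref{3.1}, \eqref{B1} and \eqref{B3},
\begin{equation}\label{3.9}
d_j\le d_{j+1}\le(1+\delta)d_j,\quad e_{j+1}\le\tfrac14e_j\quad(j<k),\qquad
T\le2\Gamma^2e_0R_0^2\le R_0^2 .
\end{equation}
So Lemma \ref{lem2.3} applies, and we may assume $e^{\beta bT}\le1+\delta$. Since $D\le b$, the function $e^{bt}\rho(m,t)$ is nondecreasing in $t$. In particular,
\begin{equation}\label{3.10}
\begin{gathered}
\rho(m,t')\ge(1-\delta)\rho(m,t)\quad(t\le t'),\qquad \theta\ge-\Theta,\\
\rho\ge\tfrac14\quad\text{and}\quad z\le4m\quad\text{for }m\le M_{-1}.
\end{gathered}
\end{equation}
The modified inward volume flux
\[
q=bz-r^2u=\int_0^m\frac{b-D}{\rho}\,dm'
\]
is nonnegative and nondecreasing in $m$, and $\dot z=bz-q$. If $V=z(m'',\cdot)-z(m',\cdot)$ with $m'<m''$, and $t'\le t''$, then
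\begin{equation}\label{3.11}
\int_{t'}^{t''}\big(q(m'',t)-q(m',t)\big)dt\le V(t')-V(t'')+\delta V(t').
\end{equation}
The bound on $\Phi$ has two further consequences. First, over any subinterval of $[0,M_{-1}]$,
\begin{equation}\label{3.12}
\int\frac{|u|}{r^2}\,dm,\quad -\int\frac u{r^2}\,dm,\quad \int\frac q{r^4}\,dm
\quad\text{differ by at most }1 .
\end{equation}
Second, since $\rho\le1+\nu$,
\begin{equation}\label{3.13}
\int_0^T\Big(P(\rho_\infty)+\int_0^\infty\rho|f_r|\,dr\Big)dt\le1 .
\end{equation}

We begin with the gas that the front has not yet reached.

\begin{lem}\label{lem3.1}
For $m_{k+1}\le m\le m_0$ and $t\le\min\{T,\tau(m)\}$,
\begin{equation}\label{3.14}
\int_0^t\max_{[0,m]}|w|\,ds\le\frac1{20\Lambda}.
\end{equation}
Moreover, $z(m_k,t_k)\ge m_k/4$, and on $[0,T]$,
\begin{equation}\label{3.15}
z(m_{k+1},t)\ge\frac{m_{k+1}}4,\qquad |I(0,t)-H(t)|\le2\Lambda,\qquad
\max_{[0,m_{k+1}]}\theta\le3\Lambda .
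\end{equation}
Finally,
\begin{equation}\label{3.16}
\rho(m,\tau(m))\ge\rho_\flat\quad\text{if }m_{k+1}\le m\le m_0\text{ and }\tau(m)\le T .
\end{equation}
\end{lem}

\begin{proof}
For $0\le j\le k$, let $S_j=[t_j,\min\{t_{j+1},T\}]$, so that $|S_j|\le\Gamma^2e_jR_j^2$. Suppose that $m'<m\le m_0$, $\tau(m)>0$ and $t\le\min\{T,\tau(m)\}$. The monotonicity of $q$, together with \eqref{3.10} and \eqref{3.12}, gives
\begin{equation}\label{3.17}
(m-m')\,q(m',t)\le r(m,t)^4\int_{m'}^m\frac q{r^4}\,dm''\le C\Lambda m^{4/3}.
\end{equation}

Take $m=m_{j+1}$ and $m'=m_{j+1}/2$. If $t\in S_j$ and $z(m',t)\ge m'/4$, then \eqref{3.17} gives
\[
w(m',t)\le\frac{q(m',t)}{3z(m',t)}\le W_j:=C\Lambda R_{j+1}^{-2}.
\]
Note that $W_j\ge2\gamma b$ and $\beta W_j|S_j|\le C_\sharp e_j$. We prove by induction on $j$ that
\begin{equation}\label{3.18}
w\le2W_j\quad\text{on }[0,m_{j+1}/2]\times S_j .
\end{equation}
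At time $t_j$ we have $w\le W_j$ on this interval, by \eqref{D3} if $j=0$ and by the previous step otherwise. As long as \eqref{3.18} holds,
\[
\int_0^tw(m',s)\,ds\le2\sum_{l\le j}W_l|S_l|\le C_\sharp e_0 .
\]
Since $\dot z=-3wz$ and $z(m',0)\ge m'/2$, this implies $z(m',t)\ge m'/4$. Hence a maximum of $w$ over $[0,m']$ that exceeds $W_j$ is not attained at $m'$, and \eqref{2.8} applies to it. The maximum therefore stays below $W_j/(1-9\beta W_j|S_j|)\le\frac32W_j$. This proves \eqref{3.18} by continuity.

Now let $m\in[m_{j+1},m_j]$ and $t\in S_j$ with $t\le\tau(m)$. Apply \eqref{3.11} and \eqref{3.17} with $m'=(1-\sqrt{e_j})m$. We obtain
\[
\int_{t_j}^tq(m,s)\,ds\le\int_{t_j}^tq(m',s)\,ds+C(m-m')
\le\frac{C\Lambda m^{1/3}|S_j|}{\sqrt{e_j}}+C\sqrt{e_j}\,m\le C_\sharp\sqrt{e_j}\,m .
\]
On $[m_{j+1}/2,m]$ we have $|w|\le b+Cq(m,\cdot)/m_{j+1}$. Together with \eqref{3.18} and $w\ge-b/3$, this yields
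\[
\int_{t_j}^t\max_{[0,m]}|w|\,ds\le C_\sharp\sqrt{e_j}.
\]
On each earlier interval $S_l$ we use this bound with $m_{l+1}\ge m$ in place of $m$. The sum is at most $C_\sharp\sqrt{e_0}$, which proves \eqref{3.14} for large $H_0$.

The two lower bounds for $z$ follow from \eqref{3.14}, $\dot z=-3wz$ and \eqref{D3}. At the center $\dot\rho=3w\rho$, so $\frac14\le\rho(0,t)\le4$ and $|\theta(0,t)|\le\Theta$. Then \eqref{2.4} at $m=0$, \eqref{3.13} and \eqref{D2} give $|I(0,t)-H(t)|\le2\Theta+3\le2\Lambda$.

Subtracting \eqref{2.4} at $m=0$ from \eqref{2.4} at $m$ gives
\begin{align*}
\theta(m,t)={}&\theta(0,t)-\int_0^m\frac u{r^2}\,dm'+\Psi(m,0)-\Psi(0,0)\\
&+\int_0^t\Big(-2\int_0^m\frac{u^2}{r^3}\,dm'-P|_{m}+P|_{0}+\int_0^{r}\rho f_r\,dr'\Big)ds .
\end{align*}
For $m\le m_{k+1}$ the right side is at most $3\Lambda$, because $\Ji\le\Lambda$ and $\Psi(m,0)-\Psi(0,0)=\int_0^mh\,r^{-1}dm'\le1$. This completes \eqref{3.15}.

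Suppose that \eqref{3.16} fails for some $m$. Then $\rho(m,s)\le2\rho_\flat$ for $s\le\tau(m)$, so $\int_0^{\tau(m)}P|_m\,ds\le1$. By \eqref{3.14}, the time integral of $2\int_0^mu^2r^{-3}dm'$ up to $\tau(m)$ is also at most $1$. The last identity, \eqref{D3}, \eqref{3.12} and \eqref{3.13} then give $\theta(m,\tau(m))\ge\Lambda-\Theta-5>\theta(\rho_\flat)$. This is a contradiction.
\end{proof}

Behind the front, the density is at least about $d_j$, except in a layer of small volume.

\begin{lem}\label{lem3.2}
Let $0\le j\le k$ and $t_j\le t\le T$. Then $\rho\ge\rho_\flat/2$ on $[m_j,M_{-1}]$, and
\begin{gather}
\rho\ge(1-C\delta)d_j\quad\text{on }[\delta M_j,M_j^*],\qquad
z(\delta M_j,t)-z(m_j,t)\le C\delta m_j,\label{3.19}\\
z(m,t)\le z(m_j,t)+C\delta m_j+2m/d_j\quad\text{for }m_j\le m\le M_j^* .\label{3.20}
\end{gather}
\end{lem}

\begin{proof}
We use \eqref{3.10} to carry lower bounds forward in time. The first assertion follows from \eqref{3.16} for $m<m_0$. For $m\ge m_0$ it follows from \eqref{D4}, since $d_0$ is large.

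We have $\delta M_i\ge m_{i-2}$, and $\delta^{1/\beta}\ge1-\delta$ by \eqref{3.1}. Hence \eqref{B2} gives $\rho\ge(1-3\delta)d_i$ on $[\delta M_i,M_i]$ for $0\le i\le j$. Consecutive intervals of this form overlap. Using those with $i\ge j-2$, together with \eqref{3.9} and, if $j\le1$, \eqref{D4}, we obtain the first part of \eqref{3.19}. Next,
\[
\int_{m_j}^{\delta M_j}\frac{dm}\rho\le\frac{2m_{j-2}}{\rho_\flat}
+\frac2{d_j}\int_0^{\delta M_j}\Big(\frac m{M_j}\Big)^{-1/\beta}dm\le C\delta m_j .
\]
This is the second part of \eqref{3.19}, and \eqref{3.20} follows.
\end{proof}

The next lemma bounds the fluid at each outer scale in terms of the value that $H$ had when the front left that scale.

\begin{lem}\label{lem3.3}
On $[0,T]$ one has $\theta_++\Jo\le2H(t)$ for all $m$, and
\begin{equation}\label{3.21}
\Jo(M_{-1},t)\le C\eta H_0,\qquad \int_0^TK(M_{-1},t)\,dt\le\frac{CH_0}\Gamma .
\end{equation}
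For $0\le i<k$,
\begin{equation}\label{3.22}
\sup_{m\ge M_i}(\theta_++\Jo)\le4H_{i+1},\qquad
\int_{t_{i+1}}^TK(M_i,t)\,dt\le\frac{CH_{i+1}}\Gamma .
\end{equation}
Consequently,
\begin{equation}\label{3.23}
\rho\le(1+\delta)d_i\quad\text{for }m\ge M_i,\ 0\le i\le k,\qquad
\rho\le(1+\delta)d_k\quad\text{for all }m .
\end{equation}
\end{lem}

\begin{proof}
First note that \eqref{3.21} holds on any interval $[0,T']\subset[0,T]$ on which $\rho\le2d_0$ for $m\ge M_0$. Indeed, in that case $r(M_{-1},t)\ge c\Gamma R_0$. Then \eqref{2.3}, \eqref{D2} and \eqref{3.9} give
\[
\Jo(M_{-1},t)^2\le2E_0\int_{c\Gamma R_0}^\infty\frac{2d_0}{r^2}\,dr\le\frac{CH_0^2}\Gamma,\qquad
\int_0^{T'}K(M_{-1},t)\,dt\le\frac{CE_0T}{\Gamma^3R_0^3}\le\frac{CH_0}\Gamma .
\]
By \eqref{D2}, \eqref{2.1} and \eqref{3.1}, this applies in particular at $t=0$.

Let $[0,T']$ be the largest subinterval of $[0,T]$ on which $\Jo(M_{-1},t)\le H_0/8$ and the first inequality in \eqref{3.22} holds for all $i<k$. These inequalities are strict at $t=0$. We show that they are strict on $[0,T']$, which forces $T'=T$.

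By \eqref{3.12}, we have $\Jo\le I+1+H_0/4$ for all $m$. Thus \eqref{2.4}, \eqref{3.13}, \eqref{D2} and $\theta\ge-\Theta$ give
\begin{equation}\label{3.24}
(\theta_++\Jo)(m,t)\le2H_0+2\int_0^tK(m,s)\,ds\le2H(t).
\end{equation}
Together with \eqref{2.1}, \eqref{3.1}, \eqref{B1} and \eqref{B3}, the bounds on $\theta_+$ imply \eqref{3.23} on $[0,T']$. Hence \eqref{3.21} holds there, and $\Jo(M_{-1},t)<H_0/8$.

Let $0\le l<k$ and $t_{l+1}\le t\le T'$. By \eqref{3.19} with $j=l+1$ and by \eqref{3.23},
\[
\rho=(1+O(\delta))d_l\quad\text{on }[M_{l+1},M_{l-1}]\times[t_{l+1},t].
\]
In particular $z(M_l,\cdot)\ge m_l/2$ on $[t_{l+1},t]$. Also $z(M_{l+1},t_{l+1})\le Cm_{l+1}$ by \eqref{3.20}. So \eqref{3.11} gives
\[
\int_{t_{l+1}}^tq(M_{l-1},s)\,ds\le Cm_{l+1}+C\delta m_{l-1}\le Cm_{l+1}.
\]
The function $a_l=\max_{[M_l,M_{l-1}]}|w|$ is at most $b+Cq(M_{l-1},\cdot)/m_l$. Therefore $\int_{t_{l+1}}^ta_l\,ds\le C\Gamma^{-3}$. Since
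\[
K(M_i,s)\le K(M_{-1},s)+\sum_{l=0}^ia_l(s)\Jo(M_l,s),
\]
the geometric growth in \eqref{B1} yields, for $t_{i+1}\le t\le T'$,
\[
\int_{t_{i+1}}^tK(M_i,s)\,ds\le\frac{CH_0}\Gamma+\frac C{\Gamma^3}\sum_{l=0}^iH_{l+1}\le\frac{CH_{i+1}}\Gamma .
\]
Splitting the integral in \eqref{3.24} at $t_{i+1}$, we conclude that $\theta_++\Jo\le3H_{i+1}$ for $m\ge M_i$ and $t\le T'$. Thus $T'=T$, and all the assertions follow.
\end{proof}

\section{Estimates on one step of the collapse}

We now follow the particle $m_k$, which plays the role of the wall of the cavity. For $t_k\le t\le T$, write
\[
M^*=M_k^*,\quad Z=z(m_k,t),\quad R=r(m_k,t),\quad q_-=q(m_k,t),\quad q_+=q(M^*,t).
\]
By \eqref{3.10} and Lemma \ref{lem3.1},
\begin{equation}\label{4.1}
\dot Z=bZ-q_-,\qquad \frac{m_{k+1}}4\le Z\le4m_k,\qquad Z(t_k)\ge\frac{m_k}4 .
\end{equation}
If $T=t_{k+1}$, then \eqref{3.16} applies to all $m\in[m_{k+1},m_k]$, and so
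\begin{equation}\label{4.2}
Z(t_{k+1})\le4m_{k+1}+2m_k/\rho_\flat\le5m_{k+1}.
\end{equation}

The first lemma justifies the formal computation in the introduction.

\begin{lem}\label{lem4.1}
One has
\begin{equation}\label{4.3}
\int_{t_k}^T(q_+-q_-)\,dt\le\frac{Cm_{k+1}}\Gamma .
\end{equation}
For $t_k\le t\le T$,
\begin{gather}
(1-C\eta)\frac{d_kq_-}R\le H(t)\le(1+C\eta)\frac{d_kq_+}R,\label{4.4}\\
\log\frac{H(t)}{H_k}=\frac16\log\frac{Z(t_k)}{Z(t)}+O(\eta\log\Gamma).\label{4.5}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{3.19} and \eqref{3.23}, the layer $[m_k,\delta M_k]$ has volume at most $C\delta m_k$, and $\rho=(1+O(\delta))d_k$ on $[\delta M_k,M^*]$. Since $M^*\le d_km_{k-2}$, \eqref{3.11} bounds the left side of \eqref{4.3} by $C\delta m_{k-2}=Cm_{k+1}/\Gamma$.

The same facts and \eqref{4.1} give $r(\delta M_k,t)\le(1+C\Gamma^{-7})R$ and $r(M^*,t)\ge c\Gamma R$. Using $dm=\rho r^2dr$ and \eqref{3.23}, we find that for $m'=m_k$,
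\begin{equation}\label{4.6}
\int_{m'}^{M^*}\frac{dm}{r^4}=(1+O(\eta))\frac{d_k}R,\qquad
\int_{m'}^{M^*}\frac{dm}{r^7}=(1+O(\eta))\frac{d_k}{4R^4}.
\end{equation}
These formulas also hold for $m'=m_{k+1}$. Indeed, $r\ge cR_{k+1}$ on $[m_{k+1},m_k]$, so this interval contributes at most $C\Gamma^4/R$ and $C\Gamma^7/R^4$, respectively, whereas $d_k\ge d_0\ge\Gamma^8$.

By Lemma \ref{lem3.3} and \eqref{B1}, $\Jo(M^*,t)\le C\eta H_k$. Also $\Ji(m_{k+1},t)\le\Lambda$. Hence \eqref{3.12} and \eqref{3.15} give
\begin{equation}\label{4.7}
\int_{m_{k+1}}^{M^*}\frac q{r^4}\,dm=(1+O(\eta))H(t).
\end{equation}
Now \eqref{4.4} follows from \eqref{4.6} and the monotonicity of $q$. In particular $q_+>0$.

Let $K_*=\int_{m_{k+1}}^{M^*}q^2r^{-7}dm$. By \eqref{4.6} and \eqref{4.4},
\[
K_*\ge(1-C\eta)\frac{d_kq_-^2}{4R^4}\ge(1-C\eta)\frac H{4R^3}\,\frac{q_-^2}{q_+}.
\]
For the upper bound, recall that $q$ is nondecreasing and $r^{-3}$ is decreasing. Chebyshev's integral inequality for the measure $r^{-4}dm$, with \eqref{4.6} and \eqref{4.7}, gives
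\[
K_*\le q_+\int_{m_{k+1}}^{M^*}\frac q{r^7}\,dm\le(1+C\eta)\frac H{4R^3}\,q_+ .
\]
Since $q_-^2/q_+\ge q_--(q_+-q_-)$ and $R^3=3Z$, it follows that
\begin{equation}\label{4.8}
\frac{2K_*}H=(1+O(\eta))\frac{q_-}{6Z}+O\Big(\frac{q_+-q_-}Z\Big).
\end{equation}

Finally, $|u^2r^{-3}-q^2r^{-7}|\le\eta q^2r^{-7}+Cb^2/(\eta r)$. Using $\Phi(T)\le b^{-2}$, we obtain
\[
H'=2K(0,t)=2(1+O(\eta))K_*+O\Big(\Lambda\max_{[0,m_{k+1}]}|w|+K(M^*,t)+\frac1\eta\Big).
\]
By Lemmas \ref{lem3.1} and \ref{lem3.3}, the integral of the last term over $[t_k,T]$ is $O(\eta H_k)$. By \eqref{4.1},
\[
\int_{t_k}^t\frac{q_-}Z\,ds=\log\frac{Z(t_k)}{Z(t)}+b(t-t_k)\le C\log\Gamma .
\]
Dividing the formula for $H'$ by $H$, integrating, and using \eqref{4.8} and \eqref{4.3}, we arrive at \eqref{4.5}.
\end{proof}

\begin{lem}\label{lem4.2}
The inequalities \eqref{B3} hold with each right side divided by $2$. If $T=t_{k+1}$, then \eqref{B1} holds for $j=k$, and
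\begin{equation}\label{4.9}
t_{k+1}-t_k\ge c\eta\,e_kR_k^2 .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{4.1}, $Z(t_k)/Z(t)\le16\Gamma^3$. If $T=t_{k+1}$, then $Z(t_k)/Z(T)\ge\Gamma^3/20$ by \eqref{4.2}. Since $20^{1/6}<2$, \eqref{4.5} gives for large $\Gamma$
\[
H(T)\le2\Gamma^{1/2}H_k,\qquad\text{and}\qquad H(T)\ge\tfrac12\Gamma^{1/2}H_k\quad\text{if }T=t_{k+1}.
\]
By \eqref{4.1} and \eqref{4.3}, $\int_{t_k}^Tq_+dt\le Cm_k$. Integrating the upper bound in \eqref{4.4}, we get
\[
H_k(T-t_k)\le Cd_km_k/R_{k+1}=C\Gamma d_kR_k^2\le\tfrac12\Gamma^2d_kR_k^2 .
\]
If $T=t_{k+1}$, then $\int_{t_k}^Tq_-dt\ge m_k/8$, while $q_-\le C\Gamma^{1/2}R_k/e_k$ by \eqref{4.4}. This proves \eqref{4.9}.

It remains to estimate $\Phi$. By Lemma \ref{lem3.3} and \eqref{2.1},
\[
\frac d{dt}\int_0^{M_{-1}}\frac{dm}r\le\Jo(0,t)\le2H(t),\qquad \|\nu\|_{L^\infty}\le2\mu+1+2\beta H(t).
\]
Furthermore, $\int_0^TH\,dt\le\Gamma^3\sum_{j\le k}d_jR_j^2\le2\Gamma^3d_0R_0^2$. At $t=0$ we have $\int_0^{M_{-1}}r^{-1}dm\le Cd_0M_{-1}^{2/3}$. Thus $\Phi(T)\le C_\sharp d_0^2R_0^2\le b^{-2}/2$ for small $R_0$.
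\end{proof}

We finally show that the acceleration of the front compresses the layer needed at the next scale.

\begin{lem}\label{lem4.3}
If $T=t_{k+1}$, then \eqref{B2} holds for $j=k+1$.
\end{lem}

\begin{proof}
Between $t_k$ and the first time at which $Z=m_k/8$, the integral of $q_-$ is at least $m_k/8$. Between the last time at which $Z=6m_{k+1}$ and $t_{k+1}$, it is at least $m_{k+1}$, by \eqref{4.2}. In view of \eqref{4.3}, each of these two intervals contains a time at which $q_+\le2q_-$. Call these times $t'<t''$. Then $Z(t')\ge m_k/8$ and $Z(t'')\le6m_{k+1}$, and \eqref{4.4} gives
\begin{equation}\label{4.10}
q_+(t')\le\frac{CH(t')R_k}{d_k},\qquad q_-(t'')\ge\frac{cH(t'')R_{k+1}}{d_k}.
\end{equation}

Fix $m\in[m_{k-1},M_{k+1}]$, and consider the inward momentum
\[
B(t)=-\int_0^mu\,dm'=\int_0^m\frac{q-bz}{r^2}\,dm' .
\]
By Lemma \ref{lem4.2}, $M_{k+1}\le2d_km_{k+1}$. So \eqref{3.20} gives $r(m,t)\le CR_k$ on $[t_k,t_{k+1}]$ and $r(m,t'')\le CR_{k+1}$. At time $t'$ we split the integral at $m_{k+1}$ and $m_k$. Using \eqref{4.10}, $m\ge\Gamma^3m_k$ and $\Lambda e_k\le1$, we obtain
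\[
B(t')\le C\Lambda R_{k+1}^2+Cq_+(t')\Big(\frac{m_k}{R_{k+1}^2}+\frac m{R_k^2}\Big)
\le\frac{CmH(t')}{d_kR_k}.
\]
At time $t''$,
\[
B(t'')\ge\frac{c(m-m_k)q_-(t'')}{R_{k+1}^2}-CbmR_{k+1}\ge\frac{cmH(t'')}{d_kR_{k+1}}.
\]
Since $H$ is nondecreasing and $R_k=\Gamma R_{k+1}$, it follows for large $\Gamma$ that
\begin{equation}\label{4.11}
B(t'')-B(t')\ge\frac{cmH_k}{d_kR_{k+1}}.
\end{equation}

On the other hand, $\Pi+P_1\ge0$. Integration by parts in \eqref{2.2} therefore gives
\[
\dot B=\int_0^m\big(r^2(\Pi+P_1)_m-f_r\big)dm'\le\big[r^2(\Pi+P_1)+bmr\big](m,t).
\]
For small $R_0$, the time integral of $bmr$ is less than half the right side of \eqref{4.11}. Hence
\begin{equation}\label{4.12}
\int_{t_k}^{t_{k+1}}(\Pi+P_1)(m,t)\,dt\ge\frac{cmH_k}{d_kR_k^2R_{k+1}}
\ge\Gamma^{-3}H_{k+1}\frac m{M_{k+1}}.
\end{equation}
Now $\Pi+P_1=\dot\theta+P+P_1\le\dot\theta+b\nu$. On this time interval $\rho(m,t)\ge\rho_\flat/2$ by Lemma \ref{lem3.2}, and $\rho(m,t)\le e^{bT}\rho(m,t_{k+1})$. By the choice of $\rho_\flat$, the left side of \eqref{4.12} is at most
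\[
\Big(\frac12+2bTe^{\beta bT}\Big)\rho(m,t_{k+1})^\beta\le\rho(m,t_{k+1})^\beta .
\]
Since $\Gamma^{-3/\beta}\ge1-\delta$ by \eqref{3.1}, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm1.1}}

We first check that the conditions on the initial data can be met.

\begin{pro}\label{pro5.1}
There are arbitrarily large $H_0$ such that, for all sufficiently small $R_0$, the set $\mathcal O(H_0,R_0)$ contains a $C^\infty$ datum equal to $(\rho_s,0)$ for $r\ge2R_0^{1/4}$.
\end{pro}

\begin{proof}
Let $\chi$ be smooth and nonincreasing, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Let $y_1=2^{1/3}$, and let $a$ be large. For $y\ge0$, define $\bar u$, $\varphi$ and $\bar\rho\ge1$ by
\begin{gather*}
\bar u(y)=-\frac a{y^2}\big(1-\chi(a(y-y_1))\big),\qquad
\varphi(y)=\int_0^y|\bar u(s)|\,\chi(20(s-y_1))\,ds,\\
\Xi(\bar\rho(y))=\varphi(y)\,\chi\Big(\frac y{10\Gamma}\Big).
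\end{gather*}
Then $(\bar\rho,\bar u)=(1,0)$ for $y\le y_1$. The function $y^2\bar u$ is nonincreasing, and $\bar u+\partial_y\Xi(\bar\rho)\le0$. We have $a/50\le\varphi\le a/10$ for $y\ge y_1+1/20$, and $\varphi$ is constant for $y\ge y_1+1/10$. Put
\[
d=\max\bar\rho,\qquad H_0=\int_0^\infty\bar\rho|\bar u|\,dy .
\]
Then $da/2\le H_0\le da$. Since $\Xi(\rho)\sim\rho^{\beta-1}/(\beta-1)$ as $\rho\to\infty$ and $\beta$ is large, for large $a$ we have
\begin{equation}\label{5.1}
H_0\le d^\beta\le\beta H_0,\qquad
\bar\rho\ge20^{-1/(\beta-1)}d\quad\text{on }[y_1+\tfrac1{20},10\Gamma].
\end{equation}
In particular $d_0\le d\le2d_0$. It follows that
\begin{equation}\label{5.2}
\sup\theta(\bar\rho)\le d\,\Xi(d)\le\frac{H_0}5,\qquad
\frac12\int_0^\infty\bar\rho\bar u^2y^2dy\le\frac{da^2}2\le\frac{2H_0^2}{d_0}.
\end{equation}

Let $\bar m(y)=\int_0^y\bar\rho s^2ds$. Then $\bar m(y_1)=2/3$. Since $d\to\infty$ and $d/a\to0$ as $a\to\infty$, we also have
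\[
\bar m(y_1+2/a)\le\tfrac34,\qquad \bar m(y_1+\tfrac1{20})>1,\qquad \bar m(10\Gamma)>\Gamma^3d_0 .
\]
For $y\le y_1+1/20$ we have $\partial_y\theta(\bar\rho)=\bar\rho|\bar u|$. Thus the function $\Psi$ associated with $(\bar\rho,\bar u)$ is constant there. In this region $y^4\le3$, so where $\bar m\ge1$,
\[
\bar\rho^\beta\ge\theta(\bar\rho)\ge\frac a3\Big(\bar m-\frac34\Big)\ge\frac{H_0}{24}\,\frac{\bar m}{d_0}.
\]
Together with \eqref{5.1} and \eqref{3.1}, this gives
\begin{equation}\label{5.3}
\bar\rho\ge(1-\delta/2)\,d_0\min\{1,\bar m/d_0\}^{1/\beta}\quad\text{for }1\le\bar m\le\Gamma^3d_0 .
\end{equation}

Now fix $a$, and define the datum by
\[
u_0(r)=R_0^{-1}\bar u(r/R_0)\,\chi(r/R_0^{1/4}),\qquad
\Xi(\rho_0(r))=\Xi(\rho_s(r))+\Xi(\bar\rho(r/R_0)).
\]
For small $R_0$ it is smooth and equals $(\rho_s,0)$ for $r\ge2R_0^{1/4}$. It satisfies $\rho_0\ge\rho_s$ and $h\le b_0-1$. Also $D\le0$ for $r\le R_0^{1/4}$, and $|D|\le CaR_0^{1/4}$ elsewhere. Hence \eqref{D1} holds for small $R_0$.

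As $R_0\to0$, the functions $\rho_0(R_0y)$ stay bounded and converge locally uniformly to $\bar\rho(y)$, and $m/R_0^3\to\bar m$ locally uniformly. The quantities $I$, $\Jo$ and $\Psi$ are invariant under the rescaling. The kinetic energy scales like $R_0$, and the potential energy is bounded by a constant times $R_0^3$. Therefore \eqref{5.2}, \eqref{5.3} and the other properties of $(\bar\rho,\bar u)$ listed above imply \eqref{D2}--\eqref{D4} for small $R_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Choose the parameters as in Section 3, with $H_0$ given by Proposition \ref{pro5.1}, and let $\mathcal O=\mathcal O(H_0,R_0)$. By \eqref{D2} and Proposition \ref{pro5.1}, assertion (i) holds for small $R_0$.

Take any datum in $\mathcal O$. The hypotheses of Proposition \ref{pro3.1} hold for $k=0$ and $T=0$, with \eqref{B3} strict. Suppose that they hold in this form for some $k$ and $T=t_k<T^*$. By continuity and Proposition \ref{pro3.1}, they then hold for every $T<T^*$ with $t_k\le T\le t_{k+1}$.

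We claim that $t_{k+1}<T^*$. Otherwise $T^*<\infty$ by \eqref{B3}, and $\rho,\rho^{-1}$ are bounded up to $T^*$ by \eqref{3.10} and \eqref{3.23}. The function $\max_{[0,m_{k+1}]}|w|$ is integrable in time by \eqref{3.14}. For $m\ge m_{k+1}$ we have $r\ge cR_{k+1}$, and so
\[
|w|\le r^{-3}\int_0^r|D|s^2ds\le CR_{k+1}^{-3/2}\|D\|_{L^2}.
\]
The right side is integrable in time by \eqref{2.3}. This contradicts Lemma \ref{lem2.4} and proves the claim.

By induction, $t_k<T^*$ for all $k$, and all the estimates of Sections 3 and 4 hold at every step. By \eqref{3.9}, $t_k\le R_0^2$. By \eqref{B1} and \eqref{B2}, $\|\rho(t_k)\|_{L^\infty}\ge d_k/2\to\infty$. Hence
\[
T^*=\lim_{k\to\infty}t_k\le R_0^2<\ve_0 .
\]

It remains to prove the rates. From now on $\asymp$, $\lesssim$ and $\gtrsim$ allow constants that depend on all the parameters, but not on $k$, $x$ or $t$. Let $t\in[t_k,t_{k+1}]$. By \eqref{B1} and \eqref{4.9}, and by \eqref{3.19} and \eqref{3.23},
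\begin{equation}\label{5.4}
T^*-t\asymp e_kR_k^2,\qquad \|\rho(t)\|_{L^\infty}^\beta\asymp H_k .
\end{equation}
By \eqref{4.4}, $q_+\gtrsim R_k/e_k$, and by \eqref{3.20}, $r(M_k^*,t)\le C\Gamma^2R_k$. Since $-u=q/r^2-br/3$ and $R_0$ is small,
\begin{equation}\label{5.5}
\|\bu(t)\|_{L^\infty}\gtrsim\frac1{e_kR_k}\asymp\frac{R_k}{T^*-t}.
\end{equation}
By \eqref{B1}, we can write $H_k=H_0\Gamma^{k\sigma_k}$ with $|\sigma_k-\frac12|\le\log2/\log\Gamma$. Then \eqref{5.4} gives
\[
R_k\asymp(T^*-t)^{n_k},\qquad H_k\asymp(T^*-t)^{-\sigma_kn_k},\qquad
n_k=\frac1{2+\sigma_k(1-1/\beta)}.
\]
Recall that $\beta\ge\Gamma$. If $\Gamma$ is large in terms of $\ve$, then $\sigma_k$, $n_k$ and $\sigma_kn_k$ are within $\ve$ of $1/2$, $2/5$ and $1/5$, respectively. Thus \eqref{5.4} and \eqref{5.5} give \eqref{1.6} and \eqref{1.7}. The bound \eqref{1.9} follows from the first and third inequalities in \eqref{3.15}.

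The lower bound in \eqref{1.8} follows from \eqref{D1} and \eqref{3.10}. For the upper bound, fix $i\ge0$. If $t\le t_{i+1}$, then $\theta\le2H_{i+1}$ everywhere by Lemma \ref{lem3.3}. If $t\ge t_{i+1}$, then $r(M_i,t)\le CR_i$ by \eqref{3.20}, and $\theta\le4H_{i+1}$ for $m\ge M_i$ by \eqref{3.22}. Hence, by \eqref{2.1},
\[
\rho(x,t)^\beta\lesssim H_i\lesssim R_i^{-\frac12-\ve}\qquad\text{for }|x|\ge CR_i,\quad 0\le t<T^* .
\]
Taking the smallest $i\ge0$ with $|x|\ge CR_i$ proves \eqref{1.8}.
\end{proof}

\end{document}
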